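\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,thmtools,thm-restate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\newcommand{\question}[2]{\begin{center}\fbox{\parbox{0.9\textwidth}{\textbf{Question #1. }#2}}\end{center}}
\renewcommand{\paragraph}[1]{\vspace{.2cm}\noindent\textbf{#1}}

\begin{document}
\title{Optimal Space Bounds for Coloring a Graph in One Pass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How many bits must an algorithm keep in order to color an $n$-vertex graph of maximum degree $\Delta$ after seeing its edges once? For every palette size between $(1+\epsilon)\Delta$ and $O(\Delta)$, we prove that the worst-case answer is $\Theta(n\log^{5/3}n)$. The lower bound also rules out $(\Delta+1)$-coloring in $O(n)$ words. For that problem, we reduce the space from $O(n\log^3 n)$ to $O(n\log^2 n)$ bits, using a palette sparsifier with an optimal number of edges. Both algorithms are built on ideas from open-addressed hashing.
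\end{abstract}

\section{Introduction}

How many bits must an algorithm keep in order to color a graph after seeing its edges once? We answer this question up to constant factors for palettes of size $(1+\epsilon)\Delta$ through $O(\Delta)$, and we improve both the upper and the lower bound for palettes of size $\Delta+1$.

\paragraph{Background.}
In \defn{streaming coloring}, the edges of a simple $n$-vertex graph $G$ of maximum degree at most $\Delta$ arrive in an arbitrary fixed order. A randomized algorithm, which knows $n$ and $\Delta$, reads them once and must output a proper coloring with probability at least $2/3$. Space is measured in bits.

The standard approach is \defn{palette sparsification}, due to Assadi, Chen, and Khanna \cite{ACK}. Before the stream begins, each vertex receives a random list of colors. The algorithm stores only the \defn{conflict edges}, whose endpoints have intersecting lists, and afterwards colors every vertex from its list. Lists of $O(\log n)$ independent colors suffice for $(\Delta+1)$-coloring \cite{ACK}. This gives $O(n\log^2n)$ conflict edges, or $O(n\log^3n)$ bits.

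For $(1+\epsilon)\Delta$ colors, Alon and Assadi \cite{AA} showed that $\Theta(\sqrt{\log n})$ independent colors per vertex are necessary and sufficient, which gives $O(n\log^2 n)$ bits. These are the best upper bounds that we know of. The best lower bound that we know of is $\Omega(n)$, even for $\Delta+1$ colors. Interactive two-party communication cannot improve it, since Flin and Mittal \cite{FM} solve that version with $O(n)$ bits.

\question{1}{What is the space complexity of one-pass coloring with $(1+\epsilon)\Delta$ colors, or with $O(\Delta)$ colors? Are $O(n)$ words enough?}

With exactly $\Delta+1$ colors, a clique must use the whole palette, so coupon collecting forces lists of logarithmic length. Independent lists pay this logarithm twice, once at each end of an edge.

\question{2}{How many conflict edges does palette sparsification need for $(\Delta+1)$-coloring, if the lists may have any distribution?}

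\paragraph{This paper: Tight bounds for streaming coloring.}
Our algorithms come from the elastic and funnel hash tables of Farach-Colton, Krapivin, and Kuszmaul \cite{FKK}. In those tables, a key makes a bounded attempt in a crowded region, and on failure it moves to a smaller region that has been kept lightly loaded. A vertex can search for a color in the same way. In Section~\ref{sec:overflow}, two such regions give the following bound.

\begin{restatable}{theorem}{thmupper}\label{thm:upper}
For every constant $\epsilon\in(0,1]$, there is a polynomial-time one-pass algorithm that uses $\lceil(1+\epsilon)\Delta\rceil$ colors and $O(n\log n\cdot\min\{\Delta,\log^{2/3}n\})$ bits.
\end{restatable}

Our main result, proved in Section~\ref{sec:lower}, is that the exponent is correct. Up to degree about $\log^{2/3}n$, no algorithm does asymptotically better than storing the entire graph.

\begin{restatable}{theorem}{thmlower}\label{thm:lower}
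For every integer constant $C\ge2$, there are constants $\Delta_0,c>0$ such that the following holds. If $\Delta_0\le\Delta\le c\log^{2/3}n$, then every one-pass algorithm that uses at most $C\Delta$ colors needs $\Omega(n\Delta\log n)$ bits.
\end{restatable}

Taking the worst case over $\Delta$, the answer to Question 1 is $\Theta(n\log^{5/3}n)$. The lower bound permits unlimited computation and free random bits, and it holds even for one-way communication between two players.

In Section~\ref{sec:funnel}, we use a full geometric sequence of regions to answer Question 2.

\begin{restatable}{theorem}{thmfunnel}\label{thm:funnel}
For all $n$ and $\Delta$, there is a distribution on subsets of $[\Delta+1]$ with the following property. If the vertices of an $n$-vertex graph of maximum degree at most $\Delta$ draw their lists independently from it, then the graph is colorable from the lists with probability $1-O(1/n)$, and it has $O(n\log n)$ conflict edges in expectation. Consequently, one-pass $(\Delta+1)$-coloring is possible in $O(n\log^2n)$ bits.
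\end{restatable}

Section~\ref{sec:sparsifier} shows that $\Omega(n\log n)$ conflict edges are necessary. We do not determine the \emph{space} complexity for exactly $\Delta+1$ colors: Theorems~\ref{thm:lower} and~\ref{thm:funnel} shrink the gap from $\log^3n$ to $\log^{1/3}n$. Also, the algorithm of Theorem~\ref{thm:funnel} finds its list coloring by exhaustive search, which fits in the stated space but takes exponential time.

\paragraph{Further history and related work.}
Sending each vertex to a random block of colors is an established way to color with slack \cite{BG,AA}. Assadi and Yazdanyar \cite{AY} use lists of unequal lengths, averaging $O(\log^2n)$, to make greedy $(\Delta+1)$-coloring succeed. Kahn and Kenney \cite{KK} found the sharp threshold for uniform lists, and smaller palettes are treated in \cite{AKM,FH}. Stronger lower bounds are known for deterministic algorithms \cite{ACS} and against adaptive adversaries \cite{CGS}. They do not apply to a randomized algorithm on a fixed stream.

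The proof of Theorem~\ref{thm:funnel} uses a sparse--dense decomposition in the style of \cite{Reed,HSS}, and it takes from \cite{ACK} the idea of giving equal colors to non-adjacent pairs in a near-clique. The proof of Theorem~\ref{thm:lower} tracks the pairs that are known to be non-edges, as in \cite{ACS}. It combines this with graph containers \cite{KW,Sap} and with a variant of the $\sqrt{p}$ phenomenon for disjoint subsets of $[p]$ under product distributions \cite{BFS,HMST}.

Throughout, $n$ is sufficiently large, $L=\lceil\log_2n\rceil$, and $q=\Delta+1$. We write $N[v]$ for the closed neighborhood of $v$.

\section{Overflow Coloring}\label{sec:overflow}

This section adapts the last layer of funnel hashing \cite{FKK}, in which a few uniform probes are backed up by buckets.

\thmupper*

\paragraph{The algorithm.}
Set $\beta=\lceil L^{2/3}\rceil$ and $t=\lceil30L^{1/3}/\epsilon\rceil$. If $\Delta<4\beta/\epsilon$, store the graph and color it greedily. Otherwise, form a \defn{main palette} of $\Delta+\lceil\epsilon\Delta/2\rceil$ colors, together with $k=\lfloor\epsilon\Delta/(4\beta)\rfloor$ disjoint \defn{buckets} of $\beta$ further colors each. This uses at most $(1+\epsilon)\Delta$ colors, and $k\ge\epsilon\Delta/(8\beta)$.

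Each vertex independently draws $t$ uniform \defn{probes} from the main palette and one uniform bucket. These make up its list. After the stream, process the vertices in a fixed order. Each takes its first probe that no neighbor is using. If there is none, the vertex \defn{overflows} and takes a color of its bucket that no neighbor is using. Only conflict edges are needed for these decisions.

\paragraph{Where the exponent comes from.}
The probes cost $O(t^2)$ edges per vertex and the buckets cost $O(\beta)$. These costs add, because the two regions are disjoint. A failure, however, requires $\beta$ vertices to miss $t$ times each. So we minimize $t^2+\beta$ subject to $t\beta=\Omega(\log n)$.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
At least an $\epsilon/3$ fraction of the main palette is always available to a vertex. Given all buckets and the probes of earlier vertices, it therefore overflows with probability at most $e^{-\epsilon t/3}$. A vertex remains uncolored only if $\beta$ of its neighbors share its bucket and overflow. This has probability at most
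\[
\binom{\Delta}{\beta}\left(\frac{e^{-\epsilon t/3}}{k}\right)^{\beta}
\le\left(\frac{8e}{\epsilon}\,e^{-10L^{1/3}}\right)^{\beta}\le n^{-5}.
\]
An edge is stored with probability at most $t^2/\Delta+1/k$, so the expected number of stored edges is $O(nL^{2/3})$. Abort if ten times this bound is exceeded, which happens with probability at most $1/10$. Each edge takes $O(L)$ bits, and the lists take $O(ntL)$ bits in total.
\end{proof}

\section{Funnel Coloring}\label{sec:funnel}

With $\Delta+1$ colors we cannot leave a region mostly empty. We instead arrange the whole palette as a funnel, and fill its levels one after another.

\thmfunnel*

Fix positive constants $1\gg\delta\gg\alpha\gg\eta\gg1/\kappa$, each sufficiently small in terms of those before it. Within the lemmas of this section, asymptotic notation hides constants independent of these four.

\paragraph{The lists.}
If $q<\kappa L$, give every vertex the full palette, and the theorem is immediate. Otherwise choose $Q=2^J-1$ so that $\beta=q/Q$ lies in $[\kappa L,3\kappa L]$. Divide the palette into $Q$ buckets of size $\lfloor\beta\rfloor$ or $\lceil\beta\rceil$. Group the buckets into \defn{levels} $A_1,\ldots,A_J$, with $|A_j|=2^{J-j}$. The list of $v$ is the union of the following buckets.
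\begin{enumerate}
\item A \defn{home} $h(v)$ and two \defn{spares} $g_1(v),g_2(v)$, uniform and independent.
\item With probability $3/4$, a uniform \defn{first choice} $a(v)$. The level of $v$ is the level of $a(v)$, or $0$ if $v$ has no first choice.
\item If $v$ has level $j<J$, a \defn{fallback} $b(v)$, uniform in $A_{j+1}$.
\end{enumerate}
A given bucket is the fallback of $v$ with probability at most $3/(2Q)$, so it belongs to the list of $v$ with probability at most $6/Q$. Two lists therefore intersect with probability at most $30/Q$.

\paragraph{Paying for coupon collection only once.}
The lists have logarithmic length, as they must, but each consists of at most five buckets. To color a clique, we offer each level more vertices than it can hold. Its buckets all fill up, and the excess occupies about half of the next level. Since a full level wastes no colors, fluctuations in the large levels do not accumulate in the small ones.

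\paragraph{Analysis.}
By a Chernoff bound, a sum of independent indicators with mean $O(\beta)$ is within $\eta\beta$ of its mean, except with probability $n^{-10}$. We use this $O(n^3)$ times, and say that the resulting statements hold \defn{with high probability}.

We also use a sequential bound. If indicators $Y_i$ have conditional probabilities $p_i$ given the past, then for every fixed $k\ge0$,
\begin{equation}\label{eq:seq}
\Pr\Big[\sum Y_i\le k\ \text{ and }\ \sum p_i\ge2k+20L\Big]\le e^{-10L}.
\end{equation}
This is Markov's inequality applied to $\prod_i2^{-Y_i}e^{p_i/2}$, whose expectation is at most $1$.

We first separate the near-cliques from the rest of the graph.

\begin{lemma}\label{lem:decomp}
The vertices can be partitioned into \defn{sparse} vertices and \defn{clusters} so that:
\begin{enumerate}
\item[(i)] Each sparse $v$ either has $|N[v]|\le(1-\alpha)q$, or has at least $\alpha q$ neighbors $u$ with $|N[v]\setminus N[u]|\ge\alpha q$.
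\item[(ii)] Each cluster $K$ has size $(1\pm7\alpha)q$, and $|N[v]\triangle K|\le16\alpha q$ for all $v\in K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $d(u,v)=|N[u]\triangle N[v]|$. Call $z$ a center if it satisfies neither alternative in (i), and put $F(z)=\{u\in N[z]:|N[z]\setminus N[u]|<\alpha q\}$. Then $|N[z]\setminus F(z)|<\alpha q$, and $d(u,z)<3\alpha q$ for $u\in F(z)$.

Consider two centers $z,z'$. If $F(z)$ meets $F(z')$, then $d(z,z')<6\alpha q$. Otherwise $|N[z]\cap N[z']|<2\alpha q$, so $d(z,z')>q$. Being within distance $6\alpha q$ is thus an equivalence relation on centers. For one representative $z$ of each class, form the cluster $K=\{v:d(v,z)\le6\alpha q\}$. The clusters are disjoint and cover all centers, which gives (i).

Counting the pairs $(v,u)\in K\times N[z]$ with $u\in N[v]$ gives $|K|(|N[z]|-6\alpha q)\le q|N[z]|$. Hence $|K|\le(1+7\alpha)q$. Since $F(z)\subseteq K\cap N[z]$ and $|F(z)|>(1-2\alpha)q$, we get $|K\triangle N[z]|\le10\alpha q$, and (ii) follows.
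\end{proof}

The sparse vertices are handled by a theorem of Molloy and Reed.

\begin{proposition}[\cite{MR}]\label{prop:MR}
For every $\sigma>0$, there is a $\gamma>0$ such that the following holds for all sufficiently large $D$. If a graph has maximum degree at most $D$, and every neighborhood spans at most $(1-\sigma)\binom D2$ edges, then its chromatic number is at most $(1-\gamma)D$.
\end{proposition}

\begin{lemma}\label{lem:sparse}
With high probability over the homes, the sparse vertices can be properly colored from their homes.
\end{lemma}
\begin{proof}
Let $G_B$ be the graph induced by the vertices with home $B$. With high probability, its maximum degree is at most $D=\lceil(1+\eta)\beta\rceil$, and each sparse $v$ in $G_B$ satisfies one of the following. Under the first alternative of (i), its degree in $G_B$ is at most $(1-\alpha/2)D$. Under the second, it has at least $\alpha\beta/2$ neighbors in $G_B$ that are each non-adjacent to at least $\alpha\beta/2$ others.

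Either way, its neighborhood in $G_B$ spans at most $(1-\alpha^2/8)\binom D2$ edges. Apply Proposition~\ref{prop:MR} to the sparse vertices of $G_B$. Since $\eta\ll\alpha$, at most $(1-\gamma)D\le\lfloor\beta\rfloor$ colors are needed.
\end{proof}

We now color the clusters one at a time. By Lemma~\ref{lem:decomp}(ii), the following hold with high probability for every cluster $K$, vertex $v\in K$, and bucket $B$:
\begin{enumerate}
\item[(P1)] $O(\alpha\beta)$ neighbors of $v$ outside $K$ have $B$ in their lists.
\item[(P2)] $O(\alpha\beta)$ vertices of $K\setminus N[v]$ have home $B$.
\end{enumerate}
When we reach $K$, condition on all homes and on all random choices outside $K$. These determine the coloring so far, as well as (P1) and (P2) for $K$, which we assume. The spares, first choices, and fallbacks in $K$ are still fresh.

Let $X(v)$ be the set of colors on the neighbors of $v$ outside $K$. We call these colors \defn{forbidden} for $v$. Writing $\nu(v)=|K\setminus N[v]|$, we have
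\begin{equation}\label{eq:forbidden}
|X(v)|\le q-|K|+\nu(v),\qquad |X(v)\cap B|=O(\alpha\beta)\ \text{ for every bucket }B.
\end{equation}
The next lemma uses the spares to prepare $K$ for the funnel.

\begin{lemma}\label{lem:prepare}
With high probability, the list coloring extends to part of $K$, leaving a set $U\subseteq K$ of uncolored vertices and a set $P$ of colors unused in $K$, such that:
\begin{enumerate}
\item[(a)] $|U|=|P|$.
\item[(b)] $|P\cap B|=(1\pm O(\delta))\beta$ for every bucket $B$.
\item[(c)] Each color of $P$ is forbidden for at most $0.27q$ vertices of $U$.
\end{enumerate}
The extension does not depend on the first choices or fallbacks in $K$.
\end{lemma}
\begin{proof}
Let $k\ge0$ be the least integer such that at least $0.99|K|$ vertices have $\nu(v)\le k$. Call these vertices \defn{typical}, and put $s=q-|K|+k$. Both $k$ and $s$ are $O(\alpha q)$. By \eqref{eq:forbidden}, typical vertices have $|X(v)|\le s$. In particular $s\ge0$.

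\emph{Step 1: Coloring $k$ non-adjacent pairs.}
Go through the vertices of $K$, inviting each with probability $\delta$. If an invited vertex $v$ is unpaired, and some unpaired $u\in K\setminus N[v]$ has $h(u)=g_1(v)$, pair them. Stop once there are $k$ pairs.

Suppose that $k\ge1$ and we end with fewer pairs. By minimality, more than $0.01|K|$ vertices have $\nu(v)\ge k$. Fewer than $2k$ vertices are paired, and each has $\nu\le16\alpha q$. So at most $64\alpha q$ vertices have more than $k/2$ paired non-neighbors. It follows that at least $q/200$ vertices end up unpaired with at least $k/2$ unpaired non-neighbors.

By (P2), those non-neighbors of such a vertex occupy at least $\max\{1,\Omega(k/(\alpha\beta))\}$ homes, and all were available at its turn. The conditional probabilities of forming a pair therefore sum to at least
\[
\frac q{200}\cdot\frac\delta Q\cdot\max\Big\{1,\Omega\Big(\frac k{\alpha\beta}\Big)\Big\}
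=\Omega\big(\delta\max\{\beta,k/\alpha\}\big)\ge2k+20L.
\]
By \eqref{eq:seq}, we obtain $k$ pairs with high probability.

With high probability, each bucket is $g_1(v)$ for at most $2\delta\beta$ invited vertices $v$. By \eqref{eq:forbidden}, we can then give each pair its own color from its common bucket, forbidden for neither vertex. The unused colors now outnumber the uncolored vertices by $(q-k)-(|K|-2k)=s$.

\emph{Step 2: Disposing of hard colors.}
Let $T$ be the set of uncolored typical vertices, so $|T|\ge0.98q$. Call an unused color \defn{hard} if it is forbidden for at least $|T|/4$ vertices of $T$. By \eqref{eq:forbidden}, each bucket has $O(\alpha\beta)$ hard colors. Write their total number as $s+k'$.

If $k'>0$, go through $T$, inviting each vertex afresh with probability $\delta$. An invited $v$ takes an unused hard color in $g_2(v)\setminus X(v)$, if there is one. Stop once $k'$ vertices have been colored.

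Suppose that we end with fewer. Let $x_v$ count the hard colors outside $X(v)$ that are still unused at the end. Initially each $v\in T$ had at least $k'$ such colors, so $x_v\ge1$. Each hard color is allowed for at most $3|T|/4$ vertices of $T$, so $\sum_{v\in T}x_v\ge k'|T|/4$. At its turn, $v$ had conditional success probability at least $(\delta/Q)\max\{1,\Omega(x_v/(\alpha\beta))\}$. These probabilities sum to $\Omega(\delta\max\{\beta,k'/\alpha\})\ge2k'+20L$. By \eqref{eq:seq}, this step also finishes with high probability.

The surplus of unused colors is still $s$, and at most $s$ of them are hard. Discard the hard ones. Then discard at most $\lceil s/Q\rceil$ more from each bucket, so that exactly $s$ are discarded in total. Let $P$ be what remains. This gives (a). Each bucket has lost $O(\delta\beta)$ colors, which gives (b). A color of $P$ is forbidden for at most $|T|/4+0.01|K|\le0.27q$ uncolored vertices, which gives (c).
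\end{proof}

It remains to run the funnel at load factor exactly $1$.

\begin{lemma}\label{lem:funnel}
With high probability, there is a bijection from $U$ to $P$ that gives each $v$ a non-forbidden color from $a(v)$ or $b(v)$.
\end{lemma}
\begin{proof}
Reveal the first choices, and let $F_B=\{v\in U:a(v)=B\}$. With high probability, $|F_B|=(3/4\pm O(\delta))\beta$, and each color of $P\cap B$ is forbidden for at most $0.21\beta$ vertices of $F_B$.

We process the levels in order, keeping the following invariant before level $j$. The colors of $P$ that have been used are exactly those in levels below $j$. All vertices of level below $j-1$ are colored, and none of level $j$ or above is.

Since $|U|=|P|$, the number of uncolored vertices of level $j-1$ is exactly
\begin{equation}\label{eq:overflow}
\sum_{i\ge j}\sum_{B\in A_i}\big(|P\cap B|-|F_B|\big)=\big(1/4\pm O(\delta)\big)\beta\,(2|A_j|-1).
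\end{equation}
Reveal their fallbacks, and let $O_B$ be the set sent to $B\in A_j$. If $j<J$, then $|A_j|\ge2$, so with high probability $0.37\beta\le|O_B|\le0.51\beta$. In particular $|O_B|+|F_B|\ge|P\cap B|$. If $j=J$, there is one bucket, and \eqref{eq:overflow} gives $|O_B|\le0.51\beta$ and $|O_B|+|F_B|=|P\cap B|$.

In both cases, we can add exactly $|P\cap B|-|O_B|\ge0.48\beta$ vertices of $F_B$ to $O_B$. Join each vertex of the resulting set to its non-forbidden colors in $P\cap B$. This bipartite graph is balanced. By \eqref{eq:forbidden}, each vertex misses at most $0.1\beta$ colors, and each color has degree at least $0.48\beta-0.21\beta=0.27\beta$.

A nonempty set of at most $|P\cap B|-0.1\beta$ vertices satisfies Hall's condition through any one member. A larger set is adjacent to every color. So there is a perfect matching, and coloring along it restores the invariant. After level $J$, all of $P$ is used, and hence all of $U$ is colored.
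\end{proof}

We can now assemble the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:funnel}]
Color the sparse vertices by Lemma~\ref{lem:sparse}, and each cluster by Lemmas~\ref{lem:prepare} and~\ref{lem:funnel}. No vertex receives a forbidden color, and within a cluster only non-adjacent pairs share a color. The total failure probability is $O(1/n)$.

The expected number of conflict edges is at most $(nq/2)(30/Q)=O(nL)$. The streaming algorithm stores them, aborting at ten times this bound. A list takes $O(L)$ bits to describe, and enumerating the list colorings takes $O(nL)$ further bits.
\end{proof}

\section{A Lower Bound for Palette Sparsification}\label{sec:sparsifier}

The number of conflict edges in Theorem~\ref{thm:funnel} is optimal, even if the lists of different vertices may be correlated.

\begin{theorem}
Let $L\le q\le\sqrt n$. Suppose that a random assignment of lists from $[q]$, chosen independently of the graph, colors each graph of maximum degree at most $\Delta$ with probability at least $2/3$. Then some such graph has $\Omega(n\log n)$ conflict edges in expectation.
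\end{theorem}
\begin{proof}
Let $G$ consist of $\lfloor n/q\rfloor$ uniformly random disjoint $q$-cliques, and put $\sigma=L/(100q)$. Fix an assignment in which some color is listed by at most $\sigma n$ vertices. Each of the first $\lfloor n/(2q)\rfloor$ cliques avoids those vertices with conditional probability at least $(1-2\sigma)^q\ge n^{-0.1}$. Such a clique cannot be colored, so this assignment succeeds with probability $o(1)$.

Thus, with probability at least $1/2$, all lists are nonempty and every color is listed by more than $\sigma n$ vertices. Then at least $n(\sigma n-1)/2$ pairs have intersecting lists. Each is an edge of $G$ with probability at least $\Delta/(2n)$, which gives $\Omega(nL)$ conflict edges in expectation.
\end{proof}

\section{A Lower Bound for All One-Pass Algorithms}\label{sec:lower}

We now drop every assumption on the form of the algorithm.

\thmlower*

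The stream is a random graph followed by random cliques. The plan is to show that, halfway through, any algorithm is in effect committed to one of a small number of list assignments. If the lists rarely intersect, the cliques defeat them. If they often intersect, the algorithm has located a constant fraction of the random edges to within a small set of pairs, at a cost of $\Omega(\log n)$ bits each.

\subsection{Definitions}

Constants in this section may depend on $C$. We use the following notation.
\begin{itemize}
\item Let $p=C\Delta$, $r=2C$, and $m=\lfloor n\Delta/20\rfloor$. Divide the vertex set $V$ into $\Delta$ \defn{blocks} whose sizes differ by at most one.
\item Draw $m$ independent uniform \defn{samples} from $V\times V$. Drop a sample if its ends lie in one block, or if one of its ends occurs in more than $\Delta/2$ samples. The others, without repetitions, form the graph $G_A$.
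\item Let $s=\lfloor\Delta/2\rfloor+1$. Independently form $G_B$ by partitioning each block uniformly at random into $s$-cliques, with fewer than $s$ vertices left over.
\item An \defn{assignment} is a tuple $(S_1,\ldots,S_p)$ of subsets of $V$. It gives $v$ the list $\Lambda(v)=\{i:v\in S_i\}$. It is \defn{thin} if at most $n^2/r^2$ pairs in $V\times V$ have intersecting lists, and \defn{crowded} otherwise.
\item A coloring $\chi$ \defn{fits} an assignment if $\chi(v)\notin\Lambda(v)$ for fewer than $n^{0.9}$ vertices $v$.
\end{itemize}
The stream lists $G_A$ and then $G_B$, each in lexicographic order. The two graphs are edge-disjoint, and their union has maximum degree at most $\Delta$.

\subsection{Thin Assignments}

If lists are usually disjoint, then a noticeable fraction of them lie inside one small set. The square root below is the source of the exponent $2/3$.

\begin{lemma}\label{lem:small}
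Let $\Lambda$ be a random subset of $[p]$ such that two independent copies intersect with probability at most $1/r^2$. Then some $T\subseteq[p]$ with $|T|\le p/r$ satisfies $\Pr[\Lambda\subseteq T]\ge(8r)^{-r\sqrt p}$.
\end{lemma}
\begin{proof}
Let $k=\lceil\sqrt p\rceil$. For each $i\in[r]$, take independent copies $\Lambda_i,\Lambda_{i,1},\ldots,\Lambda_{i,k}$, and put $R_i=\bigcup_j\Lambda_{i,j}$. Partition $[p]$ into $T_1,\ldots,T_r$ as follows. A color that lies in some $R_i$ goes to $T_i$ for the least such $i$. Every other color goes to an independent uniform part. This partition is independent of $(\Lambda_1,\ldots,\Lambda_r)$.

Let $\mathcal D$ be the event that $\Lambda_1,\ldots,\Lambda_r$ are pairwise disjoint, so $\Pr[\mathcal D]\ge1/2$. Let $\mathcal E$ be the event that $R_i\cap\Lambda_j=\emptyset$ whenever $i\ne j$. Given $\Lambda_1,\ldots,\Lambda_r$, it has probability $\prod_id_i^k$, where $d_i$ is the probability that a fresh copy avoids $\bigcup_{j\ne i}\Lambda_j$. When $\mathcal D$ and $\mathcal E$ hold, the uniform choices put every $\Lambda_i$ inside $T_i$ with probability $r^{-Z}$, where $Z=\sum_i|\Lambda_i\setminus R_i|$. Therefore
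\begin{equation}\label{eq:partition}
\Pr[\Lambda_i\subseteq T_i\text{ for all }i]\ge\frac12\,\E^*\Big[r^{-Z}\prod_id_i^k\Big].
\end{equation}
Here $\E^*$ first draws $\Lambda_1,\ldots,\Lambda_r$ conditioned on $\mathcal D$, and then, with these fixed, draws the other copies conditioned on $\mathcal E$.

Under this law, given $(\Lambda_j)_{j\ne i}$, the $k+1$ sets $\Lambda_i,\Lambda_{i,1},\ldots,\Lambda_{i,k}$ are independent and identically distributed. By symmetry, a color lies in the first and in no other with probability at most $1/(k+1)$. Thus $\E^*[Z]\le r\sqrt p$.

Integrating over $\Lambda_i$ first gives $\E^*[1/d_i]\le1/\Pr[\mathcal D]\le2$, and so $\E^*[\log_2d_i]\ge-1$. By Jensen's inequality, the right side of \eqref{eq:partition} is at least
\[
2^{-1-rk}\,r^{-r\sqrt p}\ge(8r)^{-r\sqrt p}.
\]
By independence, some fixed partition has $\prod_i\Pr[\Lambda\subseteq T_i]\ge(8r)^{-r\sqrt p}$. Take $T$ to be its smallest part.
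\end{proof}

\begin{lemma}\label{lem:thin}
For a fixed thin assignment, the probability that some proper coloring of $G_B$ fits it is at most $\exp(-n^{0.9})$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:small} to the list of a uniform vertex. We get a set $T$ with $|T|\le\Delta/2<s$. We also get a block, of size $n'\ge\lfloor n/\Delta\rfloor$, in which at least a fraction $\rho=(8r)^{-r\sqrt p}$ of the lists lie in $T$.

Reveal the first $\lfloor\rho n'/(2s)\rfloor$ cliques of this block. Each has all its lists inside $T$ with conditional probability at least $(\rho/2)^s$. If $c$ is small enough, then
\[
(\rho/2)^{s+1}=2^{-O(\Delta^{3/2})}\ge n^{-0.01}.
\]
The number of such cliques thus dominates a binomial variable with mean at least $n^{0.95}$. It is at least $n^{0.9}$, except with probability $\exp(-n^{0.9})$. In every one of these cliques, a proper coloring gives some vertex a color outside its list.
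\end{proof}

\subsection{Crowded Assignments}

The next lemma holds for all assignments at once, so it applies to one that depends on $G_A$.

\begin{lemma}\label{lem:crowded}
There is a constant $c_1>0$ such that the following holds with probability at least $0.98$. For every crowded assignment, at least $c_1m$ samples are edges of $G_A$ whose ends have intersecting lists.
\end{lemma}
\begin{proof}
At most $2^{H(\sigma)pn}$ assignments have all $|S_i|\le\sigma n$, where $\sigma\le1/2$ and $H$ is the binary entropy function. Since $pn=O(m)$, we can choose a constant $\sigma\in(0,1/r)$ that makes this at most $e^{m/(16r^2)}$. For a fixed crowded assignment, at least $m/(2r^2)$ samples have intersecting lists, except with probability $e^{-m/(8r^2)}$. So with probability $1-o(1)$, this holds for all crowded assignments of this kind.

Any other assignment has a set $S_i$ of size greater than $\sigma n$. A fixed set of that size contains both ends of at least $\sigma^2m/2$ samples, except with probability $e^{-\sigma^2m/8}$. For $\Delta_0$ large, this survives a union bound over all $2^n$ sets.

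Finally, a vertex occurs in at most $\Delta/10$ samples in expectation, so a given sample is dropped with probability $O(1/\Delta)+e^{-\Omega(\Delta)}$. For $\Delta_0$ large, Markov's inequality shows that at most $\sigma^2m/4$ samples are dropped, with probability at least $0.99$. Take $c_1=\sigma^2/4$.
\end{proof}

\subsection{From Memory States to Assignments}

To extract assignments from an arbitrary algorithm, we use a container lemma that tolerates some monochromatic edges.

\begin{lemma}\label{lem:container}
For every graph $\Gamma$ on $V$, there is a family $\mathcal F(\Gamma)$ of at most $(n+1)^{p\sqrt n}$ assignments such that:
\begin{enumerate}
\item[(a)] In each assignment, every $\Gamma[S_i]$ has maximum degree at most $\sqrt n$.
\item[(b)] Every $p$-coloring with at most $100n$ monochromatic edges in $\Gamma$ fits some assignment.
\end{enumerate}
\end{lemma}
\begin{proof}
Take neighborhoods in $\Gamma$. For $F\subseteq V$, write $N(F)=\bigcup_{v\in F}N(v)$ and
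\[
S(F)=\{v\notin N(F):|N(v)\setminus N(F)|\le\sqrt n\}.
\]
Let $\mathcal F(\Gamma)$ consist of the tuples $(S(F_1),\ldots,S(F_p))$ with all $|F_i|\le\sqrt n$. The size bound and (a) are immediate.

For (b), set aside the vertices with more than $n^{1/4}$ neighbors of their own color. There are at most $200n^{3/4}$ of them. Let $I_i$ be the remaining vertices of color $i$. Starting from $F_i=\emptyset$, repeatedly add a vertex of $I_i$ that has more than $\sqrt n$ neighbors outside $N(F_i)$. This stops within $\sqrt n$ steps. At that point $I_i\setminus N(F_i)\subseteq S(F_i)$ and $|I_i\cap N(F_i)|\le n^{3/4}$. So at most $(200+p)n^{3/4}<n^{0.9}$ vertices have a color outside their list.
\end{proof}

We combine the three lemmas by running the second half of the stream many times from the same memory state.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose that the algorithm uses $M$ bits. Fix its random string so that it succeeds with probability at least $2/3$ on our input distribution.

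Let $B_0,B_1,\ldots,B_n$ be independent copies of $G_B$. Let $\chi_j$ be the output on $G_A$ followed by $B_j$, and call $j$ \defn{good} if this output is correct. Define $\Gamma$ to be the graph of pairs that are monochromatic under no good $\chi_j$ with $j\ge1$. Then $G_A\subseteq\Gamma$, and $\Gamma$ is independent of $B_0$.

Fix a pair of vertices. By symmetry, the probability that $0$ is the only good index making it monochromatic is at most $1/(n+1)$. The expected number of pairs for which this happens is at most $n/2$. So with probability at least $2/3-1/200$, index $0$ is good and $\chi_0$ has at most $100n$ monochromatic edges in $\Gamma$. By Lemma~\ref{lem:container}, $\chi_0$ then fits an assignment in $\mathcal F(\Gamma)$.

Condition on $\Gamma$. By Lemma~\ref{lem:thin}, the probability that a proper coloring of $B_0$ fits any thin member of $\mathcal F(\Gamma)$ is at most
\[
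(n+1)^{p\sqrt n}\exp(-n^{0.9})=o(1).
\]
Hence, with probability at least $1/2$, the family $\mathcal F(\Gamma)$ has a crowded member $(S_1,\ldots,S_p)$ and the conclusion of Lemma~\ref{lem:crowded} holds. In that event, let $W$ be the set of ordered pairs that form an edge of some $\Gamma[S_i]$. Lemma~\ref{lem:container}(a) gives $|W|\le pn^{3/2}$. Since $G_A\subseteq\Gamma$, at least $c_1m$ samples lie in $W$.

We now bound the probability of the same event from above. Condition on $B_1,\ldots,B_n$, which are independent of the samples. The set $W$ is determined by the memory state after $G_A$, the good indices in $[n]$, and the assignment. It therefore belongs to a fixed family of at most $2^{M+n+pn}$ sets. A fixed set of at most $pn^{3/2}$ ordered pairs contains $c_1m$ samples with probability at most $2^m(p/\sqrt n)^{c_1m}$. Thus
\[
\frac12\le2^{M+n+pn+m}\left(\frac p{\sqrt n}\right)^{c_1m}.
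\]
Since $m=\Theta(n\Delta)$ and $p=O(\Delta)=O(\log^{2/3}n)$, we conclude that
\[
M\ge c_1m\log_2(\sqrt n/p)-O(n\Delta)=\Omega(n\Delta\log n).\qedhere
\]
\end{proof}

\end{document}
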